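\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[Soliton resolution with a delta potential]{Soliton resolution for the 1$d$ defocusing NLS with an attractive delta potential and a low power nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on the line with nonlinearity $|u|^pu$ and an attractive delta potential, for arbitrary data in $H^1$. For every mass-subcritical power $0<p<4$, we construct a compact set, independent of the data, that attracts all solutions uniformly in space. For $p$ below an absolute constant, we prove that this set consists of solitary waves and that every solution is a single solitary wave plus a remainder that tends to zero uniformly. No smallness, symmetry, decay or spectral assumption is made.
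\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of all finite-energy solutions to
\begin{equation}\label{nls}
\begin{cases}
i\partial_t u=Hu+|u|^pu,\\
u(0)=u_0\in H^1(\R),
\end{cases}
\qquad H=-\partial_x^2-2\delta(x).
\end{equation}
Any equation $i\partial_tu=-\frac12\partial_x^2u+q\delta u+\mu|u|^pu$ with $q<0<\mu$ reduces to \eqref{nls} by scaling. Equations of this type model a nonlinear wave guide with a defect \cite{GHW}. We set $k=p/2$ throughout. Solutions are global and conserve
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\Bigl(|u_x|^2+\frac{|u|^{p+2}}{k+1}\Bigr)dx-2|u(0)|^2.
\]

The potential traps part of the solution. For $0\le\omega\le1$, let
\begin{equation}\label{phi}
\phi_\omega(x)=\Bigl(\cosh(k\sqrt\omega\,|x|)+\frac{\sinh(k\sqrt\omega\,|x|)}{\sqrt\omega}\Bigr)^{-1/k}.
\end{equation}
At $\omega=0$ this means $\phi_*(x):=(1+k|x|)^{-1/k}$. For $z\in\C$ with $|z|\le z_*:=(1+k)^{1/p}$, put
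\[
\omega(z)=1-\frac{|z|^p}{1+k},\qquad Q[z]=z\phi_{\omega(z)}.
\]
If $p<4$, then $e^{i\omega(z)t}Q[z]$ is an $H^1$ solution to \eqref{nls} for each such $z$. The family starts at zero and ends at the static, algebraically decaying wave $Q_*=z_*\phi_*$. These waves are orbitally stable \cite{KO}.

Masaki, Murphy and Segata \cite{MMS} proved that for even integers $p\ge4$, every solution that is small in $H^1$ splits into a solitary wave and radiation. They asked what happens for $p<4$. The soliton resolution conjecture predicts such a splitting for data of any size. We prove this when the power is low.

\begin{theorem}[Soliton resolution]\label{T}
There is an absolute constant $p_0>0$ such that the following holds for $0<p\le p_0$. Let $u_0\in H^1$ be arbitrary. Then there exist $z_+\in[0,z_*]$ and a continuous function $z(t)$, with $|z(t)|\le z_*$, such that the solution to \eqref{nls} has the form
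\[
u(t)=Q[z(t)]+v(t)
\]
with the following properties as $t\to\infty$.
\begin{itemize}
\item $v(t)\to0$ weakly in $H^1$ and strongly in $L^r(\R)$ for all $2<r\le\infty$.
\item $|z(t)|\to z_+$, and $E(Q[z_+])\le E(u_0)$. In particular, $z_+>0$ if $E(u_0)<0$.
\item If $z_+>0$, there is a $C^1$ function $\theta$ such that
\[
\|u(t)-e^{i\theta(t)}Q[z_+]\|_{L^\infty(\R)}\to0\qtq{and}\dot\theta(t)\to\omega(z_+).
\]
\item If $z_+<z_*$, then
\[
\int_0^\infty\!\!\int_\R\bigl(\langle x\rangle^{-2}|v_x|^2+\langle x\rangle^{-5}|v|^2\bigr)\,dx\,dt<\infty.
\]
\end{itemize}
\end{theorem}

The constant $p_0$ depends neither on the data nor on the strengths of the potential and the nonlinearity. Combined with orbital stability, the theorem gives the asymptotic stability of every solitary wave, including $Q_*$.

Half of the proof works in the whole mass-subcritical range, and in particular for the cubic equation. We call a solution $U\in C(\R;H^1)$ \emph{trapped} if
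\begin{equation}\label{trapped}
\tau_U(R):=\sup_{t\in\R}\Bigl\{\int_{|x|>R}|U(t)|^2\,dx+\int_t^{t+1}\!\!\int_{|x|>R}|U_x|^2\,dx\,ds\Bigr\}\to0
\end{equation}
as $R\to\infty$. Let $\K$ be the set of initial data of trapped solutions. It is invariant under the flow and contains the solitary waves.

\begin{theorem}[Global attractor]\label{T2}
Let $0<p<4$. Then $\K$ is bounded in $H^1$ and compact in $L^2\cap L^\infty$, and
\begin{equation}\label{maxmass}
\max_{\varphi\in\K}M(\varphi)=M(Q_*).
\end{equation}
Every solution to \eqref{nls} satisfies
\[
\lim_{t\to\infty}\ \inf_{\varphi\in\K}\|u(t)-\varphi\|_{L^\infty(\R)}=0.
\]
\end{theorem}

Thus the defect retains at most the mass of $Q_*$, however large the data.

The earlier results on convergence to solitary waves for this model concern solutions that start near one of them. The work \cite{MMS} builds on those of Gustafson, Nakanishi and Tsai \cite{GNT} and Mizumachi \cite{Miz} for regular potentials. Cuccagna and Maeda \cite{CM} treated small $H^1$ data for all $p>0$. They proved local decay of the remainder in $L^2_t$, and convergence of $|z(t)|$ when $p>1$. In \cite{MMS2}, small localized perturbations of large solitary waves are treated for $p>4$ under a spectral condition. Deift and Park \cite{DP} used complete integrability to study even perturbations in the focusing cubic case.

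For large data, the closest works are those of Tao \cite{Tao} and of Soffer and Stewart \cite{SS}; see also \cite{LS}. Tao constructed a global compact attractor for radial solutions of defocusing equations with a potential in high dimensions. Theorem~\ref{T2} is a one-dimensional counterpart that allows long-range powers. Soffer and Stewart split solutions of one-dimensional defocusing equations with a potential into a free wave and a weakly localized part, which may spread slowly. These works do not identify the localized part. To do so one must exclude breathers and other recurrent localized solutions, a difficulty emphasized in \cite{Tao04}. Proposition~\ref{P:rigid} does this for \eqref{nls} when $p\le p_0$.

Our results have two limitations. First, we have not computed $p_0$, and we do not identify $\K$ for $p_0<p<4$. Second, we give no asymptotic profile for $v$. Linear scattering fails for $p\le2$; see \cite{MN}.

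The proof runs as follows. The outgoing momentum in the region $|x|>R$ is almost increasing, even when $R$ moves along a parabola. Following parabolas both forward and backward in time, we find that this momentum is almost constant at late times. Together with the pressure exerted by the nonlinearity, this forces every limit of time translates of $u$ to be trapped. The time-averaged density of a trapped solution obeys a differential inequality, which gives \eqref{maxmass}. Morawetz estimates in exterior regions were used in \cite{SS}. The two-particle identity behind Lemma~\ref{L:mor} comes from \cite{CGT,PV}, and its use to prove decay for long-range powers goes back to \cite{V}.

The bound \eqref{maxmass} is exactly what is needed to write a trapped solution as $Q[z(t)]+v(t)$ for all time, with $v$ orthogonal to $\phi_*$. We then apply a virial identity to $v$, as is done for small perturbations in \cite{KMM,CM}. Here $v$ is not small, and the main point is that the identity remains coercive. Small $p$ makes the modulation errors harmless. It does not make the nonlinearity weak: for instance, $Q_*^p$ behaves like $k^{-2}x^{-2}$ at infinity. In the tail of the solitary wave, the nonlinear term in the virial identity changes sign and is as large as the kinetic term. We control it by adding an explicit total derivative, built from the function in Lemma~\ref{L:G}.

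\subsection*{Outline of the paper} Section~\ref{S:prelim} collects identities, properties of the solitary waves, and an elementary inequality. Theorem~\ref{T2} is proved in Section~\ref{S:attractor}. Section~\ref{S:setup} introduces the decomposition $u=Q[z]+v$. Section~\ref{S:proof} contains the virial estimate and the proof of Theorem~\ref{T}.

\section{Preliminaries}\label{S:prelim}

We assume $0<p<4$ and write
\[
f(u)=|u|^pu,\qquad \gamma=\frac{k}{k+1},\qquad \rho=|u|^2,\qquad j=\Im(\bar uu_x).
\]
The notation $A\lesssim B$ means $A\le CB$. Integrals without limits are taken over $x\in\R$.

\subsection{Linear theory and well-posedness}
The operator $H$ is the self-adjoint operator associated with the form $\|u_x\|_{L^2}^2-2|u(0)|^2$ on $H^1$. Its domain consists of those $u\in H^1(\R)\cap H^2(\R\setminus\{0\})$ with $u_x(0+)-u_x(0-)=-2u(0)$.

For $u_0\in H^1$, there is a unique solution $u\in C(\R;H^1)\cap C^1(\R;H^{-1})$ to \eqref{nls}, and it conserves $M$ and $E$; see \cite[Theorem~3.7.1]{Caz} and \cite{FOO,KO}. Since $|u(0)|^2\le\|u\|_{L^2}\|u_x\|_{L^2}$, the norm $\|u\|_{L^\infty_tH^1_x}$ is bounded in terms of upper bounds for $M$ and $E$. Uniqueness holds in $L_t^\infty H^1_x$, by Gronwall's inequality in $L^2$.

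As $u_t$ is bounded in $H^{-1}$, interpolation shows that $u$ is uniformly H\"older continuous on $\R^2$. The Arzel\`a--Ascoli theorem and uniqueness then give the following.

\begin{lemma}\label{L:limit}
A sequence of solutions whose data are bounded in $H^1$ has a subsequence converging to a solution, locally uniformly on $\R^2$ and weakly in $H^1$ at each time.
\end{lemma}

\subsection{Virial identities}

\begin{lemma}\label{L:virial}
Let $v$ and $F$ be continuous in time with values in $H^1$, and suppose $iv_t=Hv+F$. Let $b$ be real, even, Lipschitz and integrable, and let $a(x)=\int_0^xb$. Then
\begin{align*}
\frac d{dt}\int a\Im(\bar vv_x)={}&\int\bigl[2b|v_x|^2+b'\Re(\bar vv_x)\bigr]-2b(0)|v(t,0)|^2\\
&+\Re\int\bar F\,(2av_x+bv).
\end{align*}
If $F=f(v)$, the last term equals $\gamma\int b|v|^{p+2}$.
\end{lemma}

\begin{proof}
If $v$ is $C^1$ with values in the domain of $H$, the left side equals
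\[
\Re\int\overline{(Hv+F)}\,(2av_x+bv).
\]
Integrate by parts on each half-line, using $a(0)=0$ and the jump condition. In general, apply this to $1_{\{H\le n\}}v$ and let $n\to\infty$. All terms in the time-integrated identity are continuous on $H^1$.
\end{proof}

\begin{lemma}\label{L:mor}
Let $u$ solve \eqref{nls}, let $\sigma\in\{0,1\}$, and put $m=1+\sigma\int_{-\infty}^x\rho$. Suppose $A'\in C_c^\infty(0,\infty)$ and $A(0)=0$. Then
\begin{align*}
\frac d{dt}\int Amj={}&\int A'm\bigl(2|u_x|^2+\gamma\rho^{k+1}\bigr)+\sigma\int A\bigl(\rho_x^2+\gamma\rho^{k+2}\bigr)\\
&+\frac12\int A''\bigl(m\rho_x-\sigma\rho^2\bigr).
\end{align*}
\end{lemma}

\begin{proof}
We have $m_t=-2\sigma j$. For $x\neq0$, we have $j_t=-P_x$ with
\[
P=2|u_x|^2+\gamma\rho^{k+1}-\tfrac12\rho_{xx}.
\]
The derivative is therefore $\int(A'm+\sigma A\rho)P-2\sigma\int Aj^2$. Now use $\rho|u_x|^2-j^2=\frac14\rho_x^2$ and integrate the terms containing $\rho_{xx}$ by parts. The computation is justified by the same spectral cutoff as above, since $f(u)\in C(\R;H^1)$.
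\end{proof}

\subsection{The solitary waves}
For $Q=Q[z]$ and $\omega=\omega(z)$, define the even functions
\[
V=|Q|^p,\qquad W=-\sgn(x)\,\phi_\omega'/\phi_\omega.
\]
On $x>0$, the function $S=\phi_\omega^{-k}$ satisfies $S''=k^2\omega S$, $S(0)=1$ and $S'(0)=k$. Also $W=S'/(kS)$. It follows that
\begin{equation}\label{W}
W(0+)=1,\qquad W'=k(\omega-W^2),\qquad W^2-\omega=\frac{1-\omega}{S^2}=\frac V{1+k}.
\end{equation}
Hence $W^2-W'=\omega+V$, which gives
\begin{equation}\label{elliptic}
HQ+\omega Q+f(Q)=0.
\end{equation}
We have $S'\ge k$, $S\ge1+kx$ and $W'\ge-kW^2$. Thus $V$ is nonincreasing on $x>0$, and there
\begin{equation}\label{Wbounds}
\frac1{1+kx}\le W\le1,\qquad \frac VW\le\frac{1+k}{1+kx},\qquad e^{-x}\le\phi_\omega\le\phi_*.
\end{equation}
In particular, $|Q|\le Q_*$ and $|Q'|\le Q_*$.

Comparing power series in $\omega$ gives $0\le\partial_\omega S\le\frac12k^2x^2S$. Differentiating the equation for $W$ gives $0\le\partial_\omega W\le k|x|$. Therefore
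\begin{equation}\label{domega}
0\le-\partial_\omega\phi_\omega\le\tfrac k2x^2\phi_*,\qquad |\partial_x\partial_\omega\phi_\omega|\le k(|x|+x^2)\phi_*.
\end{equation}
In particular, $M(Q[z])$ is a continuous, strictly increasing function of $|z|$.

\begin{lemma}\label{L:var}
If $\varphi\in H^1$ has the same mass and energy as $Q[z]$, then $\varphi=e^{i\theta}Q[z]$ for some $\theta\in\R$.
\end{lemma}

\begin{proof}
By \eqref{W}, the difference $(E+\omega M)(\varphi)-(E+\omega M)(Q)$ equals
\[
\int|\varphi_x+\sgn(x)W\varphi|^2+\int\Bigl[\frac{|\varphi|^{p+2}-|Q|^{p+2}}{k+1}-V\bigl(|\varphi|^2-|Q|^2\bigr)\Bigr].
\]
The second integrand is nonnegative by convexity. So the first integral vanishes, and $\varphi$ is a multiple of $\phi_\omega$. The mass fixes the modulus of the multiple.
\end{proof}

\subsection{An elementary inequality}
Let $L_p(s)=(s^p-1)/p$ and $L_0(s)=\log s$. For $\eta\in\C$, define
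\begin{equation}\label{g}
g_p(\eta)=1+\bigl(L_p(|\eta|)-1\bigr)\Re\eta,
\end{equation}
with $g_0(0)=1$. We write $r=|\eta-1|$ and $\Theta(r)=\min\{r^2,r^{3/2}\}$.

The function $g_0$ vanishes to second order at $\eta=1$, and
\[
|L_p(s)-\log s|\le\tfrac p2\max\{1,s^p\}\log^2s.
\]
Thus, uniformly for $0\le p\le\frac14$,
\begin{equation}\label{gp}
|g_p(\eta)|\lesssim\Theta(r),\qquad|g_p(\eta)-g_0(\eta)|\lesssim p\,\Theta(r).
\end{equation}
Note that $g_0(\eta)\to-\infty$ along the negative real axis. The next lemma compensates for this.

\begin{lemma}\label{L:G}
There are a constant $c_0>0$ and a continuous, piecewise $C^1$, nondecreasing function $G:[0,\infty)\to[0,\infty)$ such that $G+rG'+(G')^2\lesssim\Theta$ and
\[
g_0(\eta)+2G(r)-rG'(r)-\tfrac14G'(r)^2\ge c_0\Theta(r)\qtq{for all}\eta\in\C.
\]
At a corner of $G$, either one-sided derivative may be used.
\end{lemma}

\begin{proof}
Define
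\[
G_0(r)=\begin{cases}\frac12r^2,&r\le1,\\ r\log r+\frac12+\frac1{10}(r-e)_+,&r\ge1,\end{cases}
\qquad B=\tfrac14(G_0')^2+rG_0'-2G_0.
\]
We first show that
\begin{equation}\label{G0}
g_0(\eta)-B(r)\gtrsim\min\{r^2,r\}.
\end{equation}
Write $\eta=se^{i\alpha}$ and $\varphi(s)=s\log s-s+1$.

\emph{The range $r\le e$.} We claim that
\begin{equation}\label{glow}
g_0\ge0.32\,r^2\ \text{ if }r\le1,\qquad g_0\ge0.23+0.09\,r^2\ \text{ if }1\le r\le e.
\end{equation}
If $s\le1$, then $\varphi(s)\ge\frac12(1-s)^2$ and $1-\varphi(s)\ge s$. Hence
\[
g_0=\varphi(s)+(1-\varphi(s))(1-\cos\alpha)\ge\tfrac12r^2,
\]
which is enough. If $s\ge1$, write $g_0=\Gamma(r^2)$, where
\[
\Gamma(T)=1+\tfrac14(s^2+1-T)(\log s^2-2).
\]
This function is affine in $T$. We have $\Gamma(0)\ge0$, because $\log y\ge2(y-1)/(y+1)$ for $y\ge1$. We have $\Gamma(1)\ge1-e/4>0.32$, because $y(\log y-2)\ge-e$. Finally, $\Gamma(1+e^2)\ge1$. Since $0.68\,e^{-2}>0.09$, interpolation gives \eqref{glow}.

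For $r\le1$ we have $B=r^2/4$, so \eqref{G0} holds. For $1\le r\le e$, we use $(1+\log r)^2\le2r-1$ and $\varphi(r)\ge\frac r4+1-e^{1/4}$ to get
\[
B=\tfrac14(1+\log r)^2-\varphi(r)\le\tfrac r4+0.035.
\]
As $0.09r^2-\frac r4\ge-0.174$, we obtain $g_0-B\ge0.02$.

\emph{The range $r\ge e$.} Here we claim that
\[
g_0\ge0.9-(r-1)(\log r-1).
\]
If $\Re\eta\le0$, this follows from $s\le r$ and $|\Re\eta|\le r-1$. If $\Re\eta>0$ and $s\ge e$, then $g_0\ge1$. In the remaining case, the identity $2\Re\eta=s^2+1-r^2$ gives $\Re\eta<\frac12$ and $s^2>e^2-1$, so $g_0>0.9$.

In this range $B=\frac14(1.1+\log r)^2-\varphi(r)-\frac1{10}(r-2e)$. Writing $r=e^{1+y}$ with $y\ge0$, we find
\begin{align*}
g_0-B&\ge1.9+y+\tfrac e{10}(e^y-2)-\tfrac14(2.1+y)^2\\
&\ge0.27e^y-0.05y-0.25y^2\ge0.02e^y.
\end{align*}
The last step uses $e^y\ge y+\frac12y^2+\frac16y^3\ge y^2+\frac58y$. This proves \eqref{G0}.

Now take $G=G_0+\delta(r^{3/2}-1)_+$ with $0<\delta<1$. For $r>1$, the added term changes $2G-rG'-\frac14(G')^2$ by $\frac\delta2r^{3/2}+O(\delta r)$. For small $\delta$, the error is absorbed by \eqref{G0}. The upper bounds on $G$ and $G'$ are immediate.
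\end{proof}

\section{The global attractor}\label{S:attractor}

In this section, implicit constants depend only on $p$ and on an upper bound for the $L_t^\infty H^1_x$ norm of the solution. We put
\[
\beta=\frac{2-k}{2(k+1)}>0.
\]

\subsection{Exterior estimates}
Fix a smooth function $A$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$, such that $A'$ is the square of a smooth function and $A'>0$ on $(1,4)$. For $R\ge1$, let $A_R(x)=A(x/R)$. With $m$ as in Lemma~\ref{L:mor}, define
\[
I_\sigma(t,R)=\int A_Rmj\,dx,\qquad n(t,R)=\int_R^{4R}\rho\,dx,
\]
\[
D_\sigma(t,R)=\int A_R'\bigl(|u_x|^2+\tfrac\gamma2\rho^{k+1}\bigr)dx+\sigma\gamma\int A_R\rho^{k+2}\,dx.
\]
We work on the right half-line. The same statements hold on the left, since $u(t,-x)$ is also a solution.

\begin{lemma}\label{L:mono}
If $R(t)\ge1$ and $|\dot R|\le1/R$, then
\[
\frac d{dt}I_\sigma(t,R(t))\ge D_\sigma(t,R(t))-CR(t)^{-3}n(t,R(t)).
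\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:mor}. The motion of $R$ adds the term $-\dot R\int\frac xRA_R'mj$. We have $A_R'\lesssim R^{-1}$ and $|A_R''|\lesssim R^{-3/2}(A_R')^{1/2}$. So the terms without a sign are bounded by
\[
CR^{-3/2}\int(A_R')^{1/2}\bigl(|u||u_x|+\rho^2\bigr).
\]
By Young's inequality, this is at most
\[
\int A_R'\bigl(|u_x|^2+\tfrac\gamma2\rho^{k+1}\bigr)+CR^{-3}\int_R^{4R}(\rho+\rho^{3-k}).
\]
Finally, $\rho^{3-k}\lesssim\rho$ because $k<2$.
\end{proof}

\begin{proposition}\label{P:ext}
Let $u$ solve \eqref{nls}. There are numbers $I_\sigma^\infty$ such that for all $R\ge1$,
\begin{gather}
\limsup_{t\to\infty}|I_\sigma(t,R)-I_\sigma^\infty|\lesssim R^{-1},\label{ext1}\\
\limsup_{t\to\infty}\Bigl\{n(t,R)+\int_t^{t+1}\!\!\int_{2R}^{3R}|u_x|^2\,dx\,ds\Bigr\}\lesssim R^{-\beta}.\label{ext2}
\end{gather}
Moreover,
\begin{equation}\label{ext3}
\lim_{R\to\infty}\limsup_{t\to\infty}\|u(t)\|_{L^\infty(|x|>R)}=0.
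\end{equation}
If $u$ is trapped, then \eqref{ext2} holds with $\sup_{t\in\R}$ in place of the upper limit.
\end{proposition}

\begin{proof}
\emph{Step 1. The exterior momentum is almost constant.} The function $I_\sigma(t,\sqrt t)$, $t\ge1$, is bounded. By Lemma~\ref{L:mono}, its derivative is at least $-Ct^{-3/2}$. So it has a limit $I_\sigma^\infty$.

Suppose that for some $\alpha\ge0$,
\begin{equation}\label{hyp}
\limsup_{t\to\infty}n(t,R)\lesssim R^{-\alpha}\qtq{for all}R\ge1.
\end{equation}
This is true for $\alpha=0$. Fix $R$, let $t\ge R^2$, and consider the curve
\[
\tilde R(s)=(R^2+2|s-t|)^{1/2}.
\]
Lemma~\ref{L:mono} applies on both of its branches. The curve meets $\sqrt s$ at the times
\[
s_-=\tfrac13(2t+R^2)\le t\le s_+=2t-R^2.
\]
Hence
\[
I_\sigma(s_-,\sqrt{s_-})-\mathcal E(t)\le I_\sigma(t,R)\le I_\sigma(s_+,\sqrt{s_+})+\mathcal E(t),
\]
where
\[
\mathcal E(t)=C\int_\R(R^2+2|s|)^{-3/2}\,n\bigl(t+s,(R^2+2|s|)^{1/2}\bigr)\,ds.
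\]
Both $s_-$ and $s_+$ tend to infinity with $t$. Since $n$ is bounded, Fatou's lemma and \eqref{hyp} give
\begin{equation}\label{Iconst}
\limsup_{t\to\infty}|I_\sigma(t,R)-I_\sigma^\infty|\lesssim R^{-1-\alpha}.
\end{equation}
Now apply Lemma~\ref{L:mono} with constant radius on $[t,t+R^2]$. This yields
\begin{equation}\label{Dsmall}
\limsup_{t\to\infty}\int_t^{t+R^2}D_\sigma(s,R)\,ds\lesssim R^{-1-\alpha}.
\end{equation}

Taking $\alpha=0$ in \eqref{Iconst} proves \eqref{ext1}. Taking $\alpha=0$ and $\sigma=1$ in \eqref{Dsmall} gives
\[
\limsup_{t\to\infty}\int_t^{t+1}\!\!\int_{4R}^\infty|u|^{p+4}\,dx\,ds\lesssim R^{-1}.
\]
This implies \eqref{ext3}, because $u$ is uniformly continuous on $\R^2$.

\emph{Step 2. Distant shells carry little mass.} Let $R\ge4$ and $\Omega=[R/2,8R]$. Using \eqref{Dsmall} with $\alpha=0$, for a bounded number of radii and time intervals, we obtain
\begin{equation}\label{shell}
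\limsup_{t\to\infty}\int_t^{t+R^2}\!\!\int_\Omega\bigl(|u_x|^2+\rho^{k+1}\bigr)\,dx\,ds\lesssim1.
\end{equation}
Choose $0\le\chi\le1$ supported in $\Omega$, with $\chi=1$ on $[R,4R]$ and $|\chi'|\lesssim R^{-1}$. From $\rho_t=-2j_x$ we get
\[
\Bigl|\frac d{dt}\|\chi u\|_{L^2}\Bigr|\lesssim R^{-1}\|u_x\|_{L^2(\Omega)}.
\]
For $0<T\le R^2$, averaging over $[t,t+T]$ gives
\[
n(t,R)\lesssim\frac1T\int_t^{t+T}\!\!\int_\Omega\rho+\frac T{R^2}\int_t^{t+T}\!\!\int_\Omega|u_x|^2.
\]
By H\"older's inequality and \eqref{shell},
\[
\limsup_{t\to\infty}n(t,R)\lesssim(R^k/T)^{1/(k+1)}+T/R^2.
\]
The choice $T=R^{1+k/2}$ proves \eqref{hyp} with $\alpha=\beta$. Then \eqref{Dsmall} with $\alpha=\beta$ completes the proof of \eqref{ext2}.

\emph{Step 3. Trapped solutions.} If $u$ is trapped, then for any $t\in\R$ we have $I_\sigma(s,\tilde R(s))\to0$ as $s\to\pm\infty$. Following both branches to infinity gives $|I_\sigma(t,R)|\le\mathcal E(t)$. The arguments above then apply with $I_\sigma^\infty=0$ and with $\sup_{t\in\R}$ replacing each upper limit.
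\end{proof}

\subsection{Bounds for trapped solutions}

\begin{proposition}\label{P:mass}
Every trapped solution $U$ satisfies $M(U)\le M(Q_*)$. Moreover, there is $C_p$, depending only on $p$, such that
\[
\|U\|_{L_t^\infty H_x^1}\le C_p\qtq{and}\tau_U(R)\le C_pR^{-\beta}\qtq{for}R\ge2.
\]
\end{proposition}

\begin{proof}
Assume $U\ne0$. For $x\ge0$, set
\[
\varrho_T(x)=\frac1{2T}\int_0^T\bigl(|U(t,x)|^2+|U(t,-x)|^2\bigr)\,dt.
\]
By Cauchy--Schwarz, $|(\sqrt{\varrho_T})'|^2$ is at most the corresponding average of $|U_x|^2$. So along some sequence $T\to\infty$, the functions $\sqrt{\varrho_T}$ converge to a function $\sqrt\varrho$, weakly in $H^1(0,\infty)$ and locally uniformly. By \eqref{trapped}, we have $2\int_0^\infty\varrho=M(U)$.

Average Lemma~\ref{L:virial} in time and use Jensen's inequality. For every compactly supported Lipschitz $b\ge0$, we obtain
\begin{equation}\label{avg}
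\int_0^\infty\Bigl(2b\,|(\sqrt\varrho)'|^2+\tfrac12b'\varrho'+\gamma b\varrho^{k+1}\Bigr)dx\le b(0)\varrho(0).
\end{equation}
Hence, in the sense of distributions on $(0,\infty)$,
\[
\varrho''\ge4|(\sqrt\varrho)'|^2+2\gamma\varrho^{k+1}.
\]
So $\varrho$ is convex. Being integrable, it is nonincreasing, and $\varrho(0)>0$. Taking $b=(1-|x|/\eps)_+$ in \eqref{avg} and letting $\eps\to0$ gives $\varrho'(0+)\ge-2\varrho(0)$.

On the interval where $\varrho>0$, the function $\psi=-\varrho'/(2\varrho)$ therefore satisfies
\[
\psi\ge0,\qquad\psi(0+)\le1,\qquad\psi'\le-\gamma\varrho^k,
\]
the last in the sense of measures. In particular $\psi\le1$, so $\varrho$ never vanishes. Furthermore,
\[
(\psi^2)'\le-2\gamma\psi\varrho^k=\frac{(\varrho^k)'}{k+1}.
\]
Integrating from $x$ to $\infty$ gives $\psi^2\ge\varrho^k/(k+1)$. It follows that
\[
\varrho(0)^{-k/2}\ge(k+1)^{-1/2},\qquad(\varrho^{-k/2})'=k\psi\varrho^{-k/2}\ge k(k+1)^{-1/2}.
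\]
Thus $\varrho^{-k/2}\ge(1+kx)(k+1)^{-1/2}$, that is, $\varrho\le Q_*^2$. This proves the mass bound.

Next, average Lemma~\ref{L:virial} with $b=\min\{1,(2-|x|/R)_+\}$. Let $T\to\infty$, and then let $R\to\infty$ using \eqref{trapped}. Since $2|U(t,0)|^2\le\|U_x\|_{L^2}^2+M(U)$, we get
\[
\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int\bigl(|U_x|^2+\gamma|U|^{p+2}\bigr)\le M(Q_*).
\]
So the conserved energy, and with it $\|U\|_{L^\infty_tH^1_x}$, is bounded above in terms of $p$. The bound on $\tau_U$ follows by summing the last assertion of Proposition~\ref{P:ext} over a geometric sequence of radii.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Proposition~\ref{P:mass} gives the $H^1$ bound and, as $Q_*\in\K$, the identity \eqref{maxmass}. Its uniform tail bound passes to the limits in Lemma~\ref{L:limit} by weak lower semicontinuity. So $\K$ is compact in $L^2$, and hence in $L^\infty$ by interpolation.

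Let $u$ be any solution and $t_n\to\infty$. Along a subsequence, $u(t_n+\cdot)$ converges to a solution $U$ as in Lemma~\ref{L:limit}. By \eqref{ext2}, for every $t\in\R$ and $R\ge1$,
\[
\int_{R<|x|<4R}|U(t)|^2+\int_t^{t+1}\!\!\int_{2R<|x|<3R}|U_x|^2\lesssim R^{-\beta}.
\]
Summing over a geometric sequence of radii shows that $U$ is trapped. By \eqref{ext3}, the locally uniform convergence $u(t_n)\to U(0)\in\K$ is uniform on $\R$.
\end{proof}

\section{Setting up the problem}\label{S:setup}

From now on $0<p\le\frac1{10}$, and \emph{implicit constants are absolute} unless we say otherwise. In particular, they do not depend on $p$. Since $k\le\frac1{20}$,
\begin{equation}\label{decay}
\phi_*(x)\le(1+|x|/20)^{-20}\lesssim\langle x\rangle^{-20}.
\end{equation}

Let $\mathbb D=\{z\in\C:|z|\le z_*\}$. We have $|z||D\omega(z)|=p(1-\omega(z))$, which is at most $p$ and tends to zero with $z$. By \eqref{domega}, the map $z\mapsto Q[z]$ is therefore $C^1$ from $\mathbb D$ to $H^1$, and its real differential obeys
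\begin{equation}\label{DQ}
|DQ[z]\xi|\le(1+k^2x^2)\phi_*\,|\xi|.
\end{equation}

Define
\[
Y(z)=\int Q[z]\phi_*=z\int\phi_{\omega(z)}\phi_*.
\]
The last integral is a nondecreasing function of $|z|$, and it is at least $\int e^{-2|x|}=1$. So $Y$ is a $C^1$ diffeomorphism from $\mathbb D$ onto the closed disk of radius $Y(z_*)=\|Q_*\|_{L^2}\|\phi_*\|_{L^2}$, and
\begin{equation}\label{DY}
|DY(z)\xi|\ge|\xi|.
\end{equation}

Let $u$ be a solution and set $y(t)=\int u(t)\phi_*$. This function is $C^1$. On any time interval where $|y(t)|\le Y(z_*)$, we put $z=Y^{-1}(y)$ and obtain
\begin{equation}\label{decomp}
u(t)=Q[z(t)]+v(t),\qquad\int v(t)\phi_*=0.
\end{equation}
We call such an interval \emph{admissible} if, in addition,
\[
\min\{\|v(t)\|_{L^2},\|v(t)\|_{L^\infty}\}\le4
\]
at each of its times. By \eqref{elliptic} and the identity $DQ[z](iz)=iQ[z]$,
\begin{equation}\label{veq}
iv_t=Hv+F-iDQ[z]\nu,
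\end{equation}
where
\[
F=f(Q+v)-f(Q),\qquad\nu=\dot z-i\omega(z)z.
\]
Put $V_*=Q_*^p$, so that $H\phi_*=-V_*\phi_*$. Pairing \eqref{veq} with $\phi_*$ gives
\begin{equation}\label{ode}
iDY(z)\nu=\int(F-V_*v)\phi_*.
\end{equation}

We measure $v$ by
\[
\|v\|_X^2=\int(1+|x|)^{-2}|v_x|^2.
\]

\begin{lemma}\label{L:trace}
Let $\varpi=(1+k|x|)\phi_*$. If $v\in H^1$ and $\int v\phi_*=0$, then
\[
3|v(0)|^2\le\frac53\int\varpi|v_x|^2\qtq{and}|v(x)|\lesssim\langle x\rangle^{3/2}\|v\|_X.
\]
\end{lemma}

\begin{proof}
Since $\varpi'=(k-1)\sgn(x)\phi_*$, integration by parts gives
\[
2v(0)=-\int\sgn(x)\varpi v_x.
\]
The first bound follows from Cauchy--Schwarz and $\int\varpi=2/(1-2k)\le20/9$. The second follows from the first, \eqref{decay}, and $v(x)=v(0)+\int_0^xv_x$.
\end{proof}

\subsection{Summary}\label{S:summary}
On an admissible interval, the pair $(v,z)$ solves \eqref{veq} and \eqref{ode}. For a trapped solution, \emph{the whole time axis is admissible}. Indeed, Proposition~\ref{P:mass} and Cauchy--Schwarz give $|y(t)|\le Y(z_*)$. Also $\|v\|_{L^2}\le2\|Q_*\|_{L^2}\le4$, since $M(Q_*)=2z_*^2/(2-k)$ and $z_*^2\le e$.

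\section{Proof of the main result}\label{S:proof}

\subsection{Estimates for the ODE}

\begin{lemma}\label{L:ode}
On an admissible interval, $|\nu|\lesssim p\|v\|_X$.
\end{lemma}

\begin{proof}
Let $d^2=\int\langle x\rangle^2|v|^2\phi_*$. Then $d\lesssim\|v\|_X$ by Lemma~\ref{L:trace}, and $d\lesssim1$ by admissibility. By \eqref{DY}, it suffices to bound the right side of \eqref{ode} by $Cpd$. We may assume $d>0$.

By orthogonality, we may replace $V_*$ in \eqref{ode} by $V_*-V_*(0)$. This is $O(p|x|)$, so its contribution is $O(pd)$.

For the other term, let $\lambda=\max\{|z|,d\}\lesssim1$ and $\ell(\xi)=L_p(|\xi|)\xi$. Then
\[
f(\xi)=\lambda^p\xi+p\lambda^{1+p}\ell(\xi/\lambda).
\]
The linear part drops out by orthogonality, so
\begin{equation}\label{Fphi}
\int F\phi_*=p\lambda^{1+p}\int\bigl[\ell(u/\lambda)-\ell(Q/\lambda)\bigr]\phi_*.
\end{equation}
We have $|L_p(s)|\le|\log s|$ for $s\le1$, and $0\le L_p(s)\le s$ for $s\ge1$. So $|\ell(\xi)|\le1+|\xi|^2$. If $\lambda=d$, the integral on the right of \eqref{Fphi} is therefore $O(1)$, and we are done.

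If $\lambda=|z|$, we use
\begin{equation}\label{ell}
|\ell(\xi+\xi')-\ell(\xi)|\lesssim\bigl(1+\bigl|\log|\xi|\bigr|\bigr)|\xi'|+|\xi'|^2\qtq{for}0<|\xi|\le1.
\end{equation}
For $|\xi'|\le|\xi|/2$, this is the mean value theorem. Otherwise $|\xi|\le2|\xi'|$ and $s:=|\xi+\xi'|\le3|\xi'|$, and we estimate the two terms separately. When $s\le1$, we use $s\log(1/s)\le|\xi|+s\log(1/|\xi|)$.

Apply \eqref{ell} with $\xi=Q/\lambda$ and $\xi'=v/\lambda$. By \eqref{Wbounds}, $e^{-|x|}\le|\xi|\le1$. So the integral on the right of \eqref{Fphi} is $O(d/\lambda+d^2/\lambda^2)=O(d/\lambda)$, as required.
\end{proof}

\subsection{Estimates for the PDE}
For $R\ge1$, define
\[
b(x)=\begin{cases}1+|x|,&|x|\le R,\\[2pt] (1+R)\Bigl(1+\dfrac{|x|-R}{2(1+R)}\Bigr)^{-2},&|x|\ge R,\end{cases}
\qquad a(x)=\int_0^xb.
\]
Then $(1+|x|)^{-2}\le b\le1+|x|$, and $a$ is bounded. Let
\[
J_R(t)=\int a\Im(\bar vv_x)\,dx.
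\]

\begin{proposition}\label{P:virial}
There are absolute constants $p_0,c,C,R_0>0$ with the following property. If $0<p\le p_0$ and $R\ge R_0$, then on every admissible interval,
\begin{equation}\label{main}
\frac{dJ_R}{dt}\ge c\|v\|_X^2-C\int_{|x|>R}x^2\,V\min\bigl\{|v|^2,\,|Q|^{1/2}|v|^{3/2}\bigr\}\,dx.
\end{equation}
\end{proposition}

\begin{proof}
We fix a time and omit it from the notation. Lemma~\ref{L:virial} and \eqref{veq} give $\dot J_R=\mathcal L+\mathcal N+\mathcal M$, where
\begin{align*}
\mathcal L&=\int\bigl[2b|v_x|^2+b'\Re(\bar vv_x)\bigr]-2|v(0)|^2,\\
\mathcal N&=\Re\int\bar F\,(2av_x+bv),\\
\mathcal M&=-\Re\int\overline{iDQ[z]\nu}\,(2av_x+bv).
\end{align*}
By \eqref{decay}, \eqref{DQ}, and Lemmas~\ref{L:trace} and~\ref{L:ode},
\begin{equation}\label{Mbound}
|\mathcal M|\lesssim p\|v\|_X^2.
\end{equation}

\emph{Step 1. The linear term.} On $(0,R)$ we have
\[
\int_0^Rb'\Re(\bar vv_x)=\tfrac12|v(R)|^2-\tfrac12|v(0)|^2.
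\]
On $(R,\infty)$, put $w=\sqrt b\,v$ and $\kappa=b'/(2b)$. Then $\kappa'=\kappa^2$, $\kappa(R+)b(R)=-\frac12$, and $\sqrt b\,v_x=w_x-\kappa w$. Hence
\begin{align*}
\int_R^\infty\bigl[2b|v_x|^2+b'\Re(\bar vv_x)\bigr]&=\int_R^\infty\bigl[2|w_x|^2+\kappa^2|w|^2\bigr]-\tfrac12|v(R)|^2\\
&\ge\tfrac12\int_R^\infty b|v_x|^2-\tfrac12|v(R)|^2.
\end{align*}
Adding the contribution of $x<0$ and using Lemma~\ref{L:trace}, we get
\[
\mathcal L\ge\int_{|x|<R}\bigl(2b-\tfrac53\varpi\bigr)|v_x|^2+\int_{|x|>R}\bigl(\tfrac12b-\tfrac53\varpi\bigr)|v_x|^2.
\]

Let $\eps\in(0,\frac1{10})$ be an absolute constant, to be fixed in Step~3. By \eqref{decay}, there is $R_0\ge1/\eps$, depending only on $\eps$, such that $\frac53\varpi\le\eps(1+|x|)^{-2}$ for $|x|\ge R_0$. As $\varpi\le1$, we conclude that for $R\ge R_0$,
\begin{equation}\label{Lbound}
\mathcal L\ge\eps\|v\|_X^2+2(1-\eps)\int_{R_0<|x|<R}b|v_x|^2.
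\end{equation}

\emph{Step 2. A formula for the nonlinear term.} If $z=0$, then $\mathcal N=\gamma\int b|v|^{p+2}\ge0$, and \eqref{Mbound} and \eqref{Lbound} suffice. So assume $z\ne0$, and put
\[
\eta=u/Q,\qquad r=|\eta-1|=|v|/|Q|.
\]
Define
\begin{align*}
\Phi&=\frac{|u|^{p+2}-|Q|^{p+2}}{k+1}-2\Re\bigl(\overline{f(Q)}\,v\bigr),\\
N&=\Re\bigl(\bar Q\,[F-Df(Q)v]\bigr)=pV|Q|^2g_p(\eta),
\end{align*}
with $g_p$ as in \eqref{g}. By convexity, $\Phi\ge0$. Using $Q'=-\sgn(x)WQ$, one computes
\[
\Phi_x=2\Re(\bar Fv_x)-2\sgn(x)WN,\qquad\Re(\bar Fv)=(k+1)\Phi-N.
\]
Integrating by parts, we obtain
\[
\mathcal N=\int\bigl[kb\Phi+(2|a|W-b)N\bigr]\ge\int(2|a|W-b)N.
\]
By \eqref{gp}, the part of the last integral over $|x|>R$ is bounded by the error term in \eqref{main}. By symmetry, it remains to treat the interval $(0,R)$.

\emph{Step 3. Adding a total derivative.} On $(0,R)$, let $h=2paV$, and let $G$ be the function from Lemma~\ref{L:G}. The function $h|Q|^2G(r)$ is absolutely continuous and nonnegative, and it vanishes at $x=0$. Hence
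\[
\int_0^R(2aW-b)N\ge\int_0^RZ,\qquad Z:=(2aW-b)N-\partial_x\bigl[h|Q|^2G(r)\bigr].
\]
The chain rule holds almost everywhere with either choice of $G'$ at the corners, since $r_x=0$ almost everywhere on a level set of $r$. We have
\[
r_x=\frac{|v|_x}{|Q|}+Wr,\qquad\bigl||v|_x\bigr|\le|v_x|,\qquad h'\le2pbV.
\]
Therefore
\begin{equation}\label{Z}
\begin{aligned}
Z\ge{}&-h|Q|G'|v_x|+hW|Q|^2\bigl(g_p+2G-rG'\bigr)\\
&-pbV|Q|^2\bigl(g_p+2G\bigr).
\end{aligned}
\end{equation}

On $(0,R_0)$, we use $G'\lesssim r$ and $|g_p|+G+rG'\lesssim r^2$. Every term in \eqref{Z} carries a factor of $p$, so Lemma~\ref{L:trace} gives
\begin{equation}\label{near}
\int_0^{R_0}Z\ge-C(R_0)\,p\,\|v\|_X^2.
\end{equation}

On $(R_0,R)$, we have $\frac x2\le\frac ab\le\frac{1+x}2$. By \eqref{Wbounds},
\begin{equation}\label{ratios}
\frac h{bW}=4k\,\frac ab\,\frac VW\le2(1+k),\qquad\frac b{2aW}\le\frac{1+kx}x\le\eps+k.
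\end{equation}
The linear growth of $b$ was chosen to obtain the first bound. Completing the square in $|v_x|$ in \eqref{Z}, we find
\begin{align*}
&2(1-\eps)b|v_x|^2+Z\\
&\qquad\ge hW|Q|^2\Bigl[g_p+2G-rG'-\frac{h\,(G')^2}{8(1-\eps)bW}-\frac{b}{2aW}(g_p+2G)\Bigr].
\end{align*}
By \eqref{ratios}, \eqref{gp} and Lemma~\ref{L:G}, the bracket is at least
\[
g_0+2G-rG'-\tfrac14(G')^2-C_1(\eps+p)\Theta(r)\ge\bigl[c_0-C_1(\eps+p)\bigr]\Theta(r),
\]
where $C_1$ is absolute. Fix $\eps$ so that $2C_1\eps\le c_0$. Then for $p\le\eps$,
\begin{equation}\label{far}
2(1-\eps)b|v_x|^2+Z\ge0\qtq{on}(R_0,R).
\end{equation}

Now $\eps$ and $R_0$ are fixed. Adding \eqref{Mbound}, \eqref{Lbound}, \eqref{near} and \eqref{far}, we obtain \eqref{main} with coefficient $\eps-C'p$ in front of $\|v\|_X^2$, where $C'$ is absolute. Choose $p_0\le\eps$ with $C'p_0\le\eps/2$.
\end{proof}

\subsection{Completing the proof}
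Let $0<p\le p_0$. From here on, constants may depend on $p$ and on the solution. We first identify the attractor.

\begin{proposition}\label{P:rigid}
We have $\K=\{Q[z]:z\in\mathbb D\}$.
\end{proposition}

\begin{proof}
Let $U$ be trapped. By Section~\ref{S:summary}, we may write $U=Q[z]+v$ and apply \eqref{main} for all time. For fixed $R$, the function $J_R$ is bounded. Since $v$ is bounded in $L^\infty$ and $|Q|\le Q_*$, averaging \eqref{main} gives
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|v\|_X^2\,dt\lesssim\int_{|x|>R}x^2Q_*^{1/2}\,dx.
\]
By \eqref{decay}, the right side tends to zero as $R\to\infty$. So the left side vanishes.

By Lemma~\ref{L:trace}, $\|v\|_X$ controls the $H^1$ norm of $v$ on any bounded interval. The tails are controlled by \eqref{trapped} and the bounds $|Q|,|Q'|\le Q_*$. Thus
\[
\lim_{T\to\infty}\frac1T\int_0^T\|v\|_{H^1}^2\,dt=0.
\]
So there are times $t_n$ and a point $\zeta\in\mathbb D$ such that $U(t_n)\to Q[\zeta]$ in $H^1$. By the conservation laws, $U(0)$ has the mass and energy of $Q[\zeta]$. Lemma~\ref{L:var} finishes the proof.
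\end{proof}

It remains to show that a solution cannot drift along this disk.

\begin{proof}[Proof of Theorem~\ref{T}]
Let $y(t)=\int u(t)\phi_*$, and let $\tilde y(t)$ be the point of the disk $Y(\mathbb D)$ nearest to $y(t)$. Define
\[
z(t)=Y^{-1}(\tilde y(t)),\qquad v(t)=u(t)-Q[z(t)].
\]
This agrees with \eqref{decomp} whenever $|z(t)|<z_*$.

\emph{Step 1. Decay of $v$.} By Theorem~\ref{T2} and Proposition~\ref{P:rigid}, every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)\to Q[\zeta]$ uniformly, for some $\zeta\in\mathbb D$. Then $y(t_n)\to Y(\zeta)$, and so $z(t_n)\to\zeta$. Hence
\begin{equation}\label{vdecay}
\|v(t)\|_{L^\infty}\to0.
\end{equation}
As $v$ is bounded in $H^1$, the first assertion of the theorem follows.

\emph{Step 2. For fixed $R$, the function $J_R(t)$ converges as $t\to\infty$.} For $L\ge1$, put
\[
a_L(x)=a(+\infty)\sgn(x)A_L(|x|).
\]
By \eqref{vdecay}, the integral of $|v||v_x|$ over $|x|\le4L$ tends to zero. Outside this interval, $a_L$ is close to $a$. On the support of $a_L$, the difference $u-v=Q$ is small in $H^1$. Thus
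\[
\limsup_{t\to\infty}\Bigl|J_R(t)-\int a_L\Im(\bar uu_x)\Bigr|\lesssim a(+\infty)-a(4L)+\|Q_*\|_{L^2(|x|>L)}.
\]
Now use \eqref{ext1} with $\sigma=0$ on both half-lines. For large $t$, the integral on the left is within $O(L^{-1})$ of a number independent of $L$. Letting $L\to\infty$ proves the claim.

\emph{Step 3. Convergence of $|z|$.} Let $z_+=\liminf_{t\to\infty}|z(t)|$. If $z_+=z_*$, then $|z(t)|\to z_*$. Suppose instead that $z_+<z_*$, and fix $z_1\in(z_+,z_*)$.

When $|z|\le z_1$, formula \eqref{phi} gives $V\lesssim e^{-p\sqrt{\omega(z_1)}\,|x|}$. By Lemma~\ref{L:trace}, we may therefore fix $R$ so large that the error term in \eqref{main} is at most $\frac c2\|v\|_X^2$ whenever $|z|\le z_1$.

Let $[t_1,t_2]$ be an interval on which $|z|\le z_1$. By \eqref{vdecay}, it is admissible if $t_1$ is large. So Proposition~\ref{P:virial} and Step~2 give
\begin{equation}\label{L2t}
\int_{t_1}^{t_2}\|v\|_X^2\,dt\lesssim J_R(t_2)-J_R(t_1)=o(1).
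\end{equation}
Here and below, $o(1)$ tends to zero as $t_1\to\infty$, uniformly in $t_2$.

Write $F=|u|^pv+(|u|^p-V)Q$. Since $|s^p-1|\le|s-1|$ for $s\ge0$, we have $|\Im(\bar vF)|\le V|v|^2$. By \eqref{veq} and Lemmas~\ref{L:trace} and~\ref{L:ode}, it follows that on $[t_1,t_2]$,
\[
\Bigl|\frac d{dt}\|v\|_{L^2}^2\Bigr|\le2\int V|v|^2+2\int|v|\,|DQ[z]\nu|\lesssim\|v\|_X^2.
\]
On the other hand,
\[
M(u_0)=M(Q[z])+2\Re\int\bar Qv+\|v\|_{L^2}^2,
\]
and the middle term tends to zero by \eqref{vdecay}. Together with \eqref{L2t}, this gives
\begin{equation}\label{cauchy}
M(Q[z(t_2)])-M(Q[z(t_1)])=o(1).
\end{equation}

Recall that $M(Q[z])$ is continuous and strictly increasing in $|z|$. Choose $t_1$ large, with $|z(t_1)|<\frac12(z_++z_1)$. Then \eqref{cauchy} prevents $|z|$ from reaching $z_1$ at any later time. So \eqref{L2t} and \eqref{cauchy} hold for all large $t_1\le t_2$. This proves that $|z(t)|\to z_+$. With Lemma~\ref{L:trace}, it also proves the last assertion of the theorem.

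\emph{Step 4. The energy and the phase.} Along some sequence of times, $u(t)$ converges weakly in $H^1$ to a rotation of $Q[z_+]$. Since $E$ is weakly lower semicontinuous, $E(Q[z_+])\le E(u_0)$.

Suppose $z_+>0$. Then $y(t)\ne0$ for large $t$. Let $\theta(t)$ be a $C^1$ argument of $y(t)$; it is also an argument of $z(t)$. By Steps~1 and~3,
\[
\|u(t)-e^{i\theta(t)}Q[z_+]\|_{L^\infty}\to0.
\]
Finally, \eqref{nls}, \eqref{elliptic} and \eqref{vdecay} give
\[
i\dot y=\int\bigl(f(u)-V_*u\bigr)\phi_*=-\omega(z)y+o(1).
\]
Hence $\dot\theta=\Im(\dot y/y)\to\omega(z_+)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}. Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}. Comm. Pure Appl. Math. \textbf{62} (2009).

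\bibitem{CM} S. Cuccagna and M. Maeda, \emph{On stability of small solitons of the 1-D NLS with a trapping delta potential}. SIAM J. Math. Anal. \textbf{51} (2019), 4311--4331.

\bibitem{DP} P. Deift and J. Park, \emph{Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data}. Int. Math. Res. Not. (2011).

\bibitem{FOO} R. Fukuizumi, M. Ohta, and T. Ozawa, \emph{Nonlinear Schr\"odinger equation with a point defect}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{25} (2008), 837--845.

\bibitem{GHW} R. Goodman, P. Holmes, and M. Weinstein, \emph{Strong NLS soliton--defect interactions}. Phys. D \textbf{192} (2004).

\bibitem{GNT} S. Gustafson, K. Nakanishi, and T.-P. Tsai, \emph{Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves}. Int. Math. Res. Not. (2004).

\bibitem{KO} M. Kaminaga and M. Ohta, \emph{Stability of standing waves for nonlinear Schr\"odinger equation with attractive delta potential and repulsive nonlinearity}. Saitama Math. J. \textbf{26} (2009).

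\bibitem{KMM} M. Kowalczyk, Y. Martel, and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}. J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}. arXiv:2501.07732.

\bibitem{MMS} S. Masaki, J. Murphy, and J. Segata, \emph{Stability of small solitary waves for the one-dimensional NLS with an attractive delta potential}. Anal. PDE \textbf{13} (2020), 1099--1128.

\bibitem{MMS2} S. Masaki, J. Murphy, and J. Segata, \emph{Asymptotic stability of solitary waves for the $1d$ NLS with an attractive delta potential}. arXiv:2008.11645.

\bibitem{Miz} T. Mizumachi, \emph{Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential}. J. Math. Kyoto Univ. \textbf{48} (2008).

\bibitem{MN} J. Murphy and K. Nakanishi, \emph{Failure of scattering to solitary waves for long-range nonlinear Schr\"odinger equations}. Discrete Contin. Dyn. Syst. \textbf{41} (2021).

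\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}. Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{SS} A. Soffer and G. Stewart, \emph{Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential}. arXiv:2402.11366.

\bibitem{Tao04} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}. Dyn. Partial Differ. Equ. \textbf{1} (2004).

\bibitem{Tao} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}. Dyn. Partial Differ. Equ. \textbf{5} (2008).

\bibitem{V} N. Visciglia, \emph{On the decay of solutions to a class of defocusing NLS}. Math. Res. Lett. \textbf{16} (2009).

\end{thebibliography}

\end{document}
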